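\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ac}{\mathcal A}\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}\newcommand{\Ec}{\mathcal E}
\newcommand{\Hc}{\mathcal H}\newcommand{\Jc}{\mathcal J}
\newcommand{\Kc}{\mathcal K}\newcommand{\Wc}{\mathcal W}
\newcommand{\Zc}{\mathcal Z}\newcommand{\Cg}{\mathfrak C}
\newcommand{\ag}{\mathfrak a}\newcommand{\dg}{\mathfrak d}
\renewcommand{\gg}{\mathfrak g}\newcommand{\hg}{\mathfrak h}
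\newcommand{\nn}{\mathfrak n}\newcommand{\qg}{\mathfrak q}
\newcommand{\rg}{\mathfrak r}\newcommand{\sg}{\mathfrak s}
\newcommand{\tg}{\mathfrak t}\newcommand{\bH}{\mathbf H}
\newcommand{\dn}{\dim_{\rm nuc}}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Lie}{Lie}

\title[Nuclear dimension of connected groups]
{Nuclear dimension and the algebraic hull of connected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $C^*$-algebra of every connected, or almost connected, locally compact group has finite nuclear dimension. The group need not be amenable or type~I, and twisting by a cocycle is allowed. The bound depends only on the dimension of the quotient by a maximal compact subgroup, and it is polynomial for amenable groups. It comes from a structure theorem: the algebra is built from simple algebras, each elementary or $\Zc$-stable, by a bounded number of extensions and fields over finite-dimensional spaces. For connected semisimple Lie groups with finite centre we show that the nuclear dimension equals the real rank.
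\end{abstract}

\maketitle

\section{Introduction}

The $C^*$-algebra of a connected locally compact group is always nuclear. This theorem of Connes \cite[Cor.~6.9]{Co76}, which builds on work of Dixmier and Puk\'anszky, needs neither amenability nor the type~I property. Nuclearity has a quantitative refinement, the nuclear dimension $\dn$ of Winter and Zacharias \cite{WZ10}. It extends covering dimension, and its finiteness is the regularity hypothesis in the classification of simple nuclear $C^*$-algebras. One is thus led to ask which groups have $C^*$-algebras of finite nuclear dimension, and in particular whether all connected groups do.

For discrete groups this problem is put forward by Eckhardt and Wu \cite{EW24}. Following work on nilpotent groups \cite{EM18}, they bound the nuclear dimension for virtually polycyclic groups in terms of the Hirsch length. For connected groups the available results cover special classes. Simply connected nilpotent Lie groups are treated in \cite{BB17}. For exponential Lie groups, finiteness follows from Currey's finite composition series \cite{Cu92}. The theorem of Hirshberg and Wu on flows \cite{HW21} applies to the groups $\RR^k\rtimes\RR$, among them the Mautner group, and \cite{EFR23} deals with free actions of Lie groups of polynomial growth. As far as we know, the question has remained open even for connected solvable Lie groups. The basic obstacle is that the orbits in Mackey's analysis need not be locally closed.

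We answer the question for all almost connected groups. Let $G$ be such a group and $W$ a compact normal subgroup for which $G/W$ is a Lie group. If $G/W$ has dimension $n$ and its Levi factor has real rank $r$, then
\[
\dn C^*(G)<2(4n+5)^{2r+4},
\]
and the same holds for all twisted group $C^*$-algebras of $G$ (Theorem~\ref{main}). This gives a bound depending only on $\dim G/K$, where $K$ is a maximal compact subgroup, so that number takes over the role of the Hirsch length (Corollary~\ref{cor_d}). The proof shows that $C^*(G)$ is assembled from well-behaved simple algebras in boundedly many steps. It therefore also identifies the subquotients that absorb the Jiang--Su algebra~$\Zc$ (Corollary~\ref{cor_Z}). We do not expect the general bound to be sharp. For semisimple groups with finite centre we obtain the exact value (Proposition~\ref{ss}).

Our starting point is the treatment of open quasi-orbits by I.~and D.~Belti\c t\u a \cite{BB21}. For a simply connected solvable group $G$, they show that an open coadjoint quasi-orbit is a single orbit of a locally algebraic group $G^{\rm alg}\supseteq G$ with the same commutator subgroup \cite[Lemma~3.4]{BB21}. They also show that the primitive ideals over an open coadjoint orbit form a torus, homogeneous under the character group \cite[Thm.~5.7, Cor.~5.8]{BB21}. The principle we take from this is to cut $C^*(G)$ along the orbits of the hull instead of those of $G$, so that only abelian groups remain to be understood inside each piece. We apply it to all orbits, and repeatedly, since $G$ need not be solvable.

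Several other ideas are borrowed. The hull goes back to Dixmier \cite{Di69} and Puk\'anszky \cite{Pu71}, and the simple subquotients for connected Lie groups were determined by Poguntke \cite{Po83}. Induction through metaplectic covers of stabilizers is due to Duflo \cite{Du82}. Chabert, Echterhoff and Nest \cite{CEN03} combined it with stratified orbit spaces in their proof of the Connes--Kasparov conjecture. Estimating the nuclear dimension of a group algebra through fields with classifiable fibres is the method of \cite{EM18}.

Section~\ref{prel} introduces a complexity for $C^*$-algebras and recalls what we need from representation theory. Section~\ref{virt} bounds this complexity for twisted algebras of virtually abelian Lie groups. In Section~\ref{hull} we replace a Lie group by its algebraic hull, acting on an auxiliary abelian group. The induction is carried out in Section~\ref{ind}, and Section~\ref{ex} contains examples.

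\subsection*{General notation}
The identity component of a group $G$ is $G^0$, and $G$ is almost connected if $G/G^0$ is compact. Lie groups are second countable, possibly disconnected, and their Lie algebras are written in Gothic letters. Boldface letters stand for linear algebraic groups. A Levi factor is a maximal semisimple subalgebra. Group $C^*$-algebras and crossed products are the full ones. A subquotient is an ideal of a quotient, and a $C^*$-algebra is elementary if it is isomorphic to the compact operators on a nonzero Hilbert space. We write $\Kc=\Kc(\ell^2)$. A \emph{base space} is a second countable locally compact Hausdorff space.

\section{Preliminaries on fields of $C^*$-algebras and group extensions}\label{prel}

\subsection{A complexity for $C^*$-algebras}
Let $\Ac$ be separable and $X$ a base space. A $C_0(X)$-algebra structure on $\Ac$ is the same as a continuous map $f\colon\Prim\Ac\to X$. The fibre $\Ac_x$ is the quotient of $\Ac$ given by the closed set $f^{-1}(x)$.

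Nuclear dimension is invariant under stable isomorphism. It does not increase on passing to quotients, hereditary subalgebras or inductive limits. For an ideal $\Jc$ of $\Ac$, and for $f$ as above,
\begin{align}
\dn\Ac+1&\le(\dn\Jc+1)+(\dn(\Ac/\Jc)+1),\label{n_ext}\\
\dn\Ac+1&\le(\dim X+1)\sup_{x\in X}(\dn\Ac_x+1).\label{n_field}
\end{align}
See \cite{WZ10} and \cite[Lemma~2.2]{EW24}; the second estimate originates in \cite{Ca11}. We also use that a base space and its quotient by a finite group have the same dimension \cite[Ch.~9, Prop.~2.16]{Pe75}.

\begin{definition}
A separable $C^*$-algebra is \emph{basic} if it is Morita equivalent either to $\CC$ or to a unital, simple, separable, nuclear, $\Zc$-stable $C^*$-algebra with a tracial state. Let $\Cg_1\subseteq\Cg_2\subseteq\cdots$ be the smallest increasing sequence of classes of separable $C^*$-algebras such that:
\begin{enumerate}[(a)]
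\item $\Cg_1$ contains the zero algebra and the basic algebras;
\item if $\Jc\in\Cg_k$ and $\Ac/\Jc\in\Cg_l$, then $\Ac\in\Cg_{k+l}$;
\item if $\Ac$ is a $C_0(X)$-algebra over a base space with $\dim X\le d$, and all its fibres lie in $\Cg_k$, then $\Ac\in\Cg_{(d+1)k}$.
\end{enumerate}
Put $c(\Ac):=\inf\{k\mid\Ac\in\Cg_k\}$, and $c(E):=c(C^*(E))$ for a second countable locally compact group $E$.
\end{definition}

Taking $X$ discrete in (c), we see that each $\Cg_k$ is closed under countable direct sums.

\begin{lemma}\label{compl}
Let $\Ac\in\Cg_k$.
\begin{enumerate}[{\rm(i)}]
\item Every separable $\Bc$ that is Morita equivalent to a subquotient of $\Ac$ lies in $\Cg_k$.
\item We have $\dn\Ac+1\le2k$.
\item If $\Ac$ has no elementary subquotient, then $\Ac$ is $\Zc$-stable.
\item Every chain of primitive ideals of $\Ac$ has at most $k$ members.
\end{enumerate}
\end{lemma}

\begin{proof}
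By minimality, it suffices to check that each assertion holds in case (a) and is inherited in cases (b) and (c).

(i) Case (a) is clear. The Rieffel correspondence identifies $\Prim\Bc$ with a locally closed set $Y\subseteq\Prim\Ac$. In case (b) use the ideal of $\Bc$ given by $Y\cap\Prim\Jc$. In case (c) restrict the map $\Prim\Ac\to X$ to $Y$.

(ii) Basic algebras have nuclear dimension at most $1$ by \cite{CETWW21}. Now apply \eqref{n_ext} and \eqref{n_field}.

(iii) The hypothesis passes to ideals and quotients. For separable algebras, $\Zc$-stability is preserved by stable isomorphism and extensions \cite{TW07}. It passes from the fibres to a $C_0(X)$-algebra when $\dim X<\infty$ \cite[Thm.~4.6]{HRW07}.

(iv) In case (b) a chain splits into one in $\Prim\Jc$ and one in $\Prim(\Ac/\Jc)$. In case (c) it lies over a single point, since $X$ is Hausdorff.
\end{proof}

\subsection{Mackey analysis}
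Let $\Ec$ be a locally compact central extension of a group $L$ by $\TT$. We write $C^*(L,\Ec)$ for the direct summand of $C^*(\Ec)$ on which $t\in\TT$ acts as~$\bar t$. These are the twisted group $C^*$-algebras of $L$.

Let $E$ be a second countable locally compact group and $M$ a closed normal subgroup of type~I. Then $C^*(E)$ is the twisted crossed product of $C^*(M)$ by $(E,M)$ in the sense of \cite{Gr78}. For a locally closed $E$-invariant set $Y\subseteq\widehat M$, let $C^*(E)_Y$ be the twisted crossed product of the subquotient of $C^*(M)$ with spectrum $Y$. Put $c(E,Y):=c(C^*(E)_Y)$.

Full twisted crossed products preserve short exact sequences. Hence, for an invariant relatively open set $U\subseteq Y$,
\begin{equation}\label{c_ext}
c(E,Y)\le c(E,U)+c(E,Y\setminus U).
\end{equation}
An invariant continuous map $f$ from $Y$ to a base space $X$ gives invariant central multipliers, by the Dauns--Hofmann theorem. They make $C^*(E)_Y$ a $C_0(X)$-algebra, whose fibres are $C^*(E)_{f^{-1}(x)}$ by exactness. Thus
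\begin{equation}\label{c_field}
c(E,Y)\le(\dim X+1)\sup_{x\in X}c(E,f^{-1}(x)).
\end{equation}

For $\pi\in\widehat M$ with stabilizer $E_\pi$, the Mackey extension of $E_\pi/M$ by $\TT$ is
\[
\Ec_\pi:=\frac{\{(e,u)\in E_\pi\times U(\Hc_\pi)\mid u\pi(x)u^*=\pi(exe^{-1})\text{ for all }x\in M\}}{\{(x,\pi(x))\mid x\in M\}}.
\]
If the orbit $E\pi$ is locally closed, then $C^*(E)_{E\pi}$ is Morita equivalent to $C^*(E_\pi/M,\Ec_\pi)$ \cite[Thms.~17 and~18]{Gr78}. So, if every orbit in $Y$ is relatively open, \eqref{c_field} with the discrete space $X=Y/E$ gives
\begin{equation}\label{c_orb}
c(E,Y)\le\sup_{\pi\in Y}c(C^*(E_\pi/M,\Ec_\pi))\le\sup_{\pi\in Y}c(\Ec_\pi).
\end{equation}

\subsection{Algebraic actions and semisimple groups}
The next two lemmas, both essentially known, supply the maps to which we apply \eqref{c_field}.

\begin{lemma}\label{strat}
Let $\bH$ be an $\RR$-group with a rational representation on a real vector space $Y$ of dimension $k$, and let $H$ be an open subgroup of $\bH(\RR)$. There are closed $H$-invariant sets
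\[
Y=Y_k\supseteq\dots\supseteq Y_0\supseteq Y_{-1}=\emptyset
\]
and continuous $H$-invariant maps $f_j$ from $Y_j\setminus Y_{j-1}$ to base spaces of dimension at most $2j$, such that every $H$-orbit in a fibre of $f_j$ is open in that fibre.
\end{lemma}

\begin{proof}
Start with $\mathbf Y_k:=Y_\CC$, and suppose $\mathbf Y_j$ is a closed $\bH$-invariant subvariety of dimension at most $j$. By Rosenlicht's theorem \cite[Thm.~4.4]{PV94}, some invariant Zariski open dense subset $\mathbf U_j\subseteq\mathbf Y_j$ has a morphism onto a complex variety whose fibres are the $\bH$-orbits. (If $\mathbf Y_j$ is reducible, remove the intersections of its components, and apply the theorem to one component in each $\bH$-orbit of components, acted on by its stabilizer.) In its classical topology, that variety has dimension at most $2j$. The complement $\mathbf Y_{j-1}:=\mathbf Y_j\setminus\mathbf U_j$ has algebraic dimension at most $j-1$.

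Let $Y_j:=\mathbf Y_j\cap Y$ and let $f_j$ be the restriction of the morphism. A nonempty fibre of $f_j$ is the set of real points of a smooth $\RR$-variety $\bH y$ with $y\in Y$. It is a manifold whose tangent space at each point $y'$ is $\hg y'$, so the $H$-orbits are open in it.
\end{proof}

\begin{lemma}\label{HC}
Let $S$ be a connected semisimple Lie group with centre $Z$, and let $l$ be the rank of $\sg_\CC$. The map $\widehat S\to\widehat Z\times\CC^l$ given by the central and infinitesimal characters is continuous and has discrete fibres.
\end{lemma}

\begin{proof}
If $\pi_i\to\pi$, then along a subnet there are normalized positive definite coefficients of $\pi_i$ converging locally uniformly to one of $\pi$. They converge as distributions, and they are eigendistributions of $Z$ and of the centre of $U(\sg_\CC)$. Hence the eigenvalues converge, which proves continuity.

Let $K\subseteq S$ be the preimage of a maximal compact subgroup of $S/Z$. By Harish-Chandra \cite{HC}, $S$ is liminal, and only finitely many $\pi\in\widehat S$ with given central and infinitesimal characters contain a given $\delta\in\widehat K$. Fix $\zeta\in\widehat Z$ and a $\delta$ on which $Z$ acts by $\zeta$. The $\delta$-isotypic projection is an integral over the compact group $K/Z$, and it is a multiplier of the quotient of $C^*(S)$ defined by $\zeta$. Thus containing $\delta$ is an open condition on representations with central character $\zeta$. Every point of a fibre therefore has a finite neighbourhood in that fibre. Since points are closed, the fibre is discrete.
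\end{proof}

\section{Twisted $C^*$-algebras of virtually abelian Lie groups}\label{virt}

Our induction ends with the following algebras. It is essential that the bound does not depend on the twist or on the index of the abelian subgroup.

\begin{proposition}\label{va}
Let $L$ be a Lie group with an open, compactly generated abelian subgroup $L_1$ of finite index, and assume $\dim\widehat{L_1}\le m$. Then $c(C^*(L,\Ec))\le m+1$ for every central extension $\Ec$ of $L$ by $\TT$.
\end{proposition}

\begin{proof}
Replacing $L_1$ by the intersection of its conjugates, we may assume it is normal. Put $F:=L/L_1$, let $\Ec_1\subseteq\Ec$ be the preimage of $L_1$, and let $\Ac:=C^*(L_1,\Ec_1)$. We use three known facts.
\begin{itemize}
\item If $Z\subseteq L_1$ is the image of the centre of $\Ec_1$, then $\Prim\Ac$ is homeomorphic to $\widehat Z$ \cite[Prop.~34]{Gr78}. In particular it is a manifold of dimension at most $m$.
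\item Since $\Ec_1$ is compactly generated and nilpotent of class at most two, each primitive quotient of $C^*(\Ec_1)$ is stably isomorphic to $\CC$ or to a simple noncommutative torus \cite{Po83}, \cite{Po97}.
\item A simple noncommutative torus is nuclear, has a unique tracial state and is approximately divisible \cite{BKR92}. It is therefore $\Zc$-stable \cite{TW08}.
\end{itemize}

By \cite[Thms.~3.4 and~4.1]{PR89}, $C^*(L,\Ec)$ is stably isomorphic to $(\Ac\otimes\Kc)\rtimes_\beta F$ for an action $\beta$ of $F$. This is a $C_0(X)$-algebra over $X:=(\Prim\Ac)/F$, and $\dim X\le m$. Its fibre over the orbit of $P$ is Morita equivalent to $\Bc\rtimes F_P$, where $\Bc:=(\Ac/P)\otimes\Kc$ and $F_P$ is the stabilizer of $P$. It remains to show that $\Bc\rtimes F_P\in\Cg_1$.

Choose a nonzero projection $q\in\Bc$ and set
\[
\Bc':=\Bc\otimes\operatorname{End}(\ell^2(F_P)),\qquad
p:=\sum_{g\in F_P}\beta_g(q)\otimes e_{g,g},\qquad \Dc:=p\Bc'p.
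\]
The projection $p$ is full and is fixed by $\beta\otimes\operatorname{Ad}\lambda$, where $\lambda$ is the regular representation. So $\Dc\rtimes F_P$ is a full corner of $\Bc'\rtimes F_P$, which is a matrix algebra over $\Bc\rtimes F_P$.

If $\Bc\simeq\Kc$, then $\Dc\rtimes F_P$ is finite-dimensional. Otherwise $\Dc$ is unital, simple, separable, nuclear and $\Zc$-stable, with a unique tracial state. By Sato's theorem \cite{Sa19}, the crossed product of such an algebra by any action of a countable amenable group is $\Zc$-stable. Moreover $\Dc\rtimes F_P$ is nuclear, has a faithful tracial state, and is a finite direct sum of simple algebras \cite[Thm.~3.1]{Ri80}. In both cases it is a finite direct sum of basic algebras.
\end{proof}

\section{Passing to the algebraic hull}\label{hull}

We now separate a Lie group into an algebraic part $H$ and an abelian part $B$. The group $B$ records how the original group sits in its hull, and it stays unchanged during the induction.

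\begin{definition}\label{pair}
An \emph{algebraic pair} $(H,B)$ consists of a Lie group $H$ acting continuously by automorphisms on an abelian Lie group $B$, with the following data.
\begin{enumerate}[(P1)]
\item A homomorphism $\varphi\colon H\to\bH(\RR)$ to the real points of an $\RR$-group, which is a local isomorphism and whose kernel $\Gamma$ contains some $\ZZ^k$ with finite index.
\item A circle subgroup $\TT\subseteq B$, fixed pointwise by $H$, such that $B/\TT$ is a vector group on which $H$ acts through a finite quotient.
\end{enumerate}
The \emph{size} of the pair is $\dim H+k+\dim(B/\TT)$. Its \emph{real rank} is that of a Levi factor of $\hg$.
\end{definition}

We identify $\hg$ with the Lie algebra of $\bH(\RR)$. The group $\Gamma$ acts trivially on $\hg$, so it centralizes $H^0$. Since $\bH(\RR)$ has finitely many components, $H^0\Gamma$ has finite index in $H$.

\begin{proposition}\label{embed}
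Let $G$ be a Lie group of dimension $n$ with finitely many components. There is an algebraic pair $(H,B)$ of size at most $4n$ such that $\gg$ and $\hg$ have isomorphic Levi factors and $C^*(G)$ is Morita equivalent to a quotient of $C^*(B\rtimes H)$.
\end{proposition}

\begin{proof}
A maximal compact subgroup of $G$ meets every component, and hence so does some finite subgroup $F$ \cite[Thm.~6.74]{HM13}. Thus $G$ is a quotient of $G_1\rtimes F$, where $G_1$ is the universal cover of $G^0$. We may assume $G=G_1\rtimes F$.

\emph{Step 1: a hull of controlled dimension.}
By Ado's theorem \cite[Ch.~I, \S7]{Bou}, $\gg$ has a faithful representation in which its centre acts by nilpotent operators. Integrate it to $G_1$ and induce to $G$. The differential of the induced representation still has both properties. Let $\mathbf G$ be the Zariski closure of the image of $G$, and let $\mathbf C$ be the largest central torus of $\mathbf G^0$. This torus is defined over $\RR$ and normal in $\mathbf G$. An element of $\gg\cap\Lie\mathbf C$ is both semisimple and nilpotent, so it is zero.

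Put $\bH:=\mathbf G/\mathbf C$ and $\hg:=\Lie\bH(\RR)$. Then $\gg\subseteq\hg$, and no proper algebraic subalgebra of $\hg_\CC$ contains $\gg$. Hence $[\hg,\hg]=[\gg,\gg]$ by Chevalley's theorem \cite[\S7]{Bo91}. In particular $\gg$ is an ideal of $\hg$ with the same Levi factors.

The group $\bH^0$ has no nontrivial central torus. Indeed, the preimage of such a torus is a normal torus of $\mathbf G^0$, and so is central. Let $\mathbf T$ be a maximal torus of $\bH$. The kernel of its action on $\gg_\CC$ is central in $\bH^0$ by Zariski density, hence finite. Therefore $\dim\mathbf T\le n$. The quotient $\bH^0/[\bH^0,\bH^0]\mathbf T$ is a vector group, so every subspace of its Lie algebra is algebraic. It follows that $\gg_\CC+\Lie\mathbf T$ is algebraic and thus equals $\hg_\CC$. We conclude that $\dim\hg\le2n$.

\emph{Step 2: the group $H$.}
Let $H_1$ be the universal cover of $\bH(\RR)^0$. The group $F$ acts on it through its image in $\bH(\RR)$. Put $H:=H_1\rtimes F$, with the natural map $\varphi$ to $\bH(\RR)$. The kernel of $\varphi$ contains $\pi_1(\bH(\RR)^0)$ with finite index. This fundamental group is finitely generated abelian, and its rank is the dimension of the centre of a maximal compact subgroup. That is at most $\dim\mathbf T\le n$, so (P1) holds with $k\le n$.

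\emph{Step 3: the group $B$.}
Since $H_1$ is simply connected, the ideal $\gg$ integrates to a closed simply connected subgroup, which we identify with $G_1$. So $G$ is closed in $H$, and $V:=H/G=H_1/G_1$ is a vector group of dimension at most $n$. Here $H_1$ acts on $V$ by translations and $F$ acts linearly. Therefore $H$ acts on the group of functions
\[
B:=\{v\mapsto t\,e^{i\langle\lambda,v\rangle}\mid t\in\TT,\ \lambda\in V^*\}\simeq\TT\times V^*,
\]
and (P2) holds. The size of $(H,B)$ is at most $2n+n+n$.

The characters of $B$ that restrict to the identity on $\TT$ are the evaluations at points of $V$. They form a closed and open subset of $\widehat B$, equivariantly homeomorphic to $H/G$. Thus $C_0(H/G)\rtimes H$ is a direct summand of $C^*(B\rtimes H)=C_0(\widehat B)\rtimes H$. By the imprimitivity theorem \cite{Gr78}, it is Morita equivalent to $C^*(G)$.
\end{proof}

\section{Almost connected groups have $C^*$-algebras of finite nuclear dimension}\label{ind}

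By the Gleason--Yamabe theorem, every almost connected locally compact group has arbitrarily small compact normal subgroups with Lie quotient. So the following result applies to all these groups.

\begin{theorem}\label{main}
Let $G$ be an almost connected locally compact group and $W$ a compact normal subgroup such that $G/W$ is a Lie group. Let $n=\dim G/W$, and let $r$ be the real rank of a Levi factor of its Lie algebra. If $\Ac$ is $C^*(G)$ or any twisted group $C^*$-algebra of $G$, then
\[
\dn\Ac<2(4n+5)^{2r+4}.
\]
If $G$ is second countable, then $c(\Ac)\le(4n+5)^{2r+4}$.
\end{theorem}

We first study algebraic pairs. In the next three lemmas, $(H,B)$ is an algebraic pair of size at most $m$, and $E:=B\rtimes H$. Let $\rg$ be the radical of $\hg$, and set
\[
\dg:=[\hg,\hg],\qquad \nn:=[\hg,\rg].
\]
Then $\nn=\dg\cap\rg$, and $\nn$ acts by nilpotent operators in every finite-dimensional representation of $\hg$ \cite[Ch.~I, \S\S5--6]{Bou}. Let $D$ and $N$ be the corresponding connected subgroups of $H$. We call the pair \emph{terminal} if $[\hg,\nn]=0$.

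\begin{lemma}\label{closed}
The subgroups $N\subseteq D$ centralize $B$ and are closed and normal in~$E$. The map $\varphi$ takes $N$ isomorphically onto the real points of a unipotent $\RR$-group.
\end{lemma}

\begin{proof}
The group $H^0$ acts trivially on $\TT$ and on $B/\TT$. Such automorphisms of $B$ commute with each other, so $D$ acts trivially on $B$. As $\dg$ and $\nn$ are characteristic ideals, $D$ and $N$ are normal in $E$.

The ideal $\dg$ is the Lie algebra of the derived group of $\bH^0$, and $\nn$ is that of a unipotent $\RR$-subgroup. Hence $D$ and $N$ are identity components of preimages of closed subgroups, so they are closed. The real points of a unipotent group form a connected, simply connected group, so the covering $\varphi|_N$ is an isomorphism.
\end{proof}

\begin{lemma}\label{term}
If $(H,B)$ is terminal, then $c(E)\le(m+1)^2$.
\end{lemma}

\begin{proof}
Let $\sg$ be a Levi factor of $\hg$ and $S$ the corresponding connected subgroup. We have $[\sg,[\sg,\rg]]\subseteq[\sg,\nn]=0$, so $[\sg,\rg]=0$ by complete reducibility. Thus $\dg=\sg\oplus\nn$. The group $S\cap N$ is central in $S$, and the linear semisimple group $\varphi(S)$ has finite centre. Since $\varphi$ is injective on the torsion-free group $N$, we get $S\cap N=\{1\}$. Therefore
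\[
M:=\TT\times D=\TT\times N\times S
\]
is a closed normal subgroup of $E$, of type~I, with $N$ a vector group.

Choose a subgroup $\Gamma_1\simeq\ZZ^k$ of finite index in $\Gamma$ that acts trivially on $B/\TT$. Then $E_1:=B\rtimes H^0\Gamma_1$ is open and of finite index in $E$. It acts on $M$ by inner automorphisms, because $B$, $\Gamma_1$ and the radical of $H^0$ centralize $M$. Furthermore,
\[
E_1/M=(B/\TT)\times(H^0\Gamma_1/D)
\]
is a quotient of $\RR^a\times\ZZ^k$ with $a+k\le m$. So Proposition~\ref{va} applies to $E_\pi/M\supseteq E_1/M$, and
\begin{equation}\label{term_eq}
c(C^*(E_\pi/M,\Ec_\pi))\le m+1\qquad\text{for all }\pi\in\widehat M.
\end{equation}

With the notation of Lemma~\ref{HC}, we have a continuous $E$-equivariant map
\[
\widehat M\to X:=\widehat\TT\times\widehat N\times\widehat Z\times\CC^l
\]
with discrete fibres. The centre $Z$ of $S$ is finitely generated of rank at most $l$. Hence $\dim X\le\dim\nn+3l\le\dim\dg\le m$. Since $E_1$ acts trivially on $X$, the group $E$ acts through a finite quotient. So $X/E$ is a base space of dimension at most $m$, and the fibres of $\widehat M\to X/E$ are closed and discrete. Now apply \eqref{c_field}, \eqref{c_orb} and \eqref{term_eq}.
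\end{proof}

\begin{lemma}\label{step}
There are algebraic pairs $(H_\nu,B)$, $\nu\in\nn^*$, of size at most $m$, such that
\[
c(E)\le(m+1)^2\sup_{\nu\in\nn^*}c(B\rtimes H_\nu).
\]
Each of them is terminal or has smaller real rank than $(H,B)$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to single orbits.}
The Kirillov map $\nn^*/N\to\widehat N$, $N\nu\mapsto\pi_\nu$, is an $H$-equivariant homeomorphism \cite{Br73}, and $B$ acts trivially on $\widehat N$. Apply Lemma~\ref{strat} to the action of $\varphi(H)$ on $\nn^*$. The sets and maps it provides are $N$-invariant, so they descend to $\widehat N$. By \eqref{c_ext}--\eqref{c_orb},
\begin{equation}\label{step_eq}
c(E)\le\sum_{j=0}^{\dim\nn}(2j+1)\sup_\nu c(\Ec_{\pi_\nu})\le(m+1)^2\sup_\nu c(\Ec_{\pi_\nu}).
\end{equation}

\emph{Step 2: the Mackey extension.}
Fix $\nu$ and put $\pi:=\pi_\nu$. Let $H(\nu)$ and $N(\nu)$ be the stabilizers of $\nu$, so that $E_\pi=(B\rtimes H(\nu))N$. By Duflo's theorem \cite{Du72}, there are a central extension $\widetilde H\to H(\nu)$, $h\mapsto\bar h$, with kernel $\ZZ/2$, and a continuous unitary representation $U$ of $\widetilde H$ on $\Hc_\pi$ such that
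\[
U(h)\pi(x)U(h)^*=\pi(\bar hx\bar h^{-1})\qquad(h\in\widetilde H,\ x\in N).
\]
The extension is pulled back from the metaplectic group of $\nn/\nn(\nu)$. As $\Gamma$ acts trivially on $\nn$, it lies in $H(\nu)$ and its preimage is $\widetilde\Gamma\simeq\Gamma\times\ZZ/2$.

The group $N(\nu)$ is connected and simply connected. We identify it with the identity component of its preimage, a closed normal subgroup of $\widetilde H$. By Schur's lemma, $U(x)=\chi(x)\pi(x)$ for $x\in N(\nu)$, where $\chi$ is a continuous character. Conjugating this identity by $U(h)$ shows that $\chi$ is $\widetilde H$-invariant. So $Q:=(\ker\chi)^0$ is closed and normal in $\widetilde H$, and it acts trivially on $B$. Define
\[
H_\nu:=\widetilde H/Q.
\]
The map
\[
(B\rtimes\widetilde H)\times\TT\to\Ec_\pi,\qquad((b,h),t)\mapsto[(b,\bar h),\,tU(h)],
\]
is a continuous surjective homomorphism, trivial on $Q$. Hence $C^*(\Ec_\pi)$ is a quotient of $C^*(B\rtimes H_\nu)\otimes c_0(\ZZ)$, and $c(\Ec_\pi)\le c(B\rtimes H_\nu)$. With \eqref{step_eq} this gives the stated inequality.

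\emph{Step 3: $(H_\nu,B)$ is an algebraic pair.}
Condition (P2) is inherited. The group $\varphi(H(\nu))$ is open in the real points of the stabilizer of $\nu$ in $\bH$. So its Zariski closure $\mathbf L$ has Lie algebra $\hg(\nu)_\CC$. By Lemma~\ref{closed}, $\varphi$ maps $Q$ isomorphically onto $\mathbf Q(\RR)$ for a unipotent $\RR$-subgroup $\mathbf Q$, which is normal in $\mathbf L$ by Zariski density. The induced map $H_\nu\to(\mathbf L/\mathbf Q)(\RR)$ is a local isomorphism with kernel $\widetilde\Gamma Q/Q\simeq\widetilde\Gamma$. Thus (P1) holds with the same $k$, and the size has not increased.

\emph{Step 4: the real rank.}
Let $\nn_1:=[\hg(\nu),\operatorname{rad}\hg(\nu)]$. Its image in $\hg_\nu=\hg(\nu)/\qg$ is $[\hg_\nu,\operatorname{rad}\hg_\nu]$. If $\nn_1\subseteq\nn$, this image lies in $\nn(\nu)/\qg$. That ideal is central because $\qg=\ker d\chi$ and $\chi$ is invariant. So in this case $(H_\nu,B)$ is terminal.

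Suppose $\nn_1\not\subseteq\nn$, and let $p\colon\hg\to\hg/\rg$ be the quotient map. Since $\nn_1\subseteq\dg$ and $\dg\cap\rg=\nn$, we have $p(\nn_1)\ne0$. The subalgebra $p(\nn_1)$ is normalized by $p(\hg(\nu))$. It consists of nilpotent elements, because $\nn_1$ acts nilpotently in the representation $\operatorname{ad}\circ p$ of $\hg(\nu)$. By the Borel--Tits theorem \cite{BT71}, the normalizer of such a subalgebra lies in a proper parabolic subalgebra $\mathfrak p$ of the real semisimple algebra $\hg/\rg$. As $\qg$ and $\rg$ are solvable, a Levi factor of $\hg_\nu$ embeds in a maximal semisimple subalgebra of $\mathfrak p$. The latter has smaller real rank than $\hg/\rg$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For an algebraic pair of size at most $m$ and real rank $r$, we claim that
\[
c(B\rtimes H)\le(m+1)^{2r+4}.
\]
We use induction on $r$. Each pair given by Lemma~\ref{step} satisfies $c(B\rtimes H_\nu)\le(m+1)^{2r+2}$. This follows from Lemma~\ref{term} if the pair is terminal, as it must be when $r=0$, and from the induction hypothesis otherwise. The claim follows. By Proposition~\ref{embed} and Lemma~\ref{compl}(i), we obtain
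\begin{equation}\label{lie}
c(L)\le(4\dim L+1)^{2r+4}
\end{equation}
for every Lie group $L$ with finitely many components and Levi factor of real rank~$r$.

Now let $G$ be as in the statement. A central extension of $G$ by $\TT$ is again almost connected, and the preimage of $W$ is compact with the same quotient $G/W$. So it suffices to treat $\Ac=C^*(G)$.

Assume $G$ is second countable. Since $\widehat W$ is discrete, the stabilizer $G_\pi$ of each $\pi\in\widehat W$ is open. Hence $\Ec_\pi$ is a central extension by $\TT$ of an open subgroup of $G/W$. It is a Lie group of dimension $n+1$ with finitely many components and Levi factor of real rank $r$. By \eqref{c_orb} and \eqref{lie}, $c(G)\le(4n+5)^{2r+4}$. Lemma~\ref{compl}(ii) gives the bound on the nuclear dimension.

In general, the compact normal subgroups $W'\subseteq W$ with $G/W'$ a Lie group form a downward directed family with trivial intersection. The algebras $C^*(G/W')$ are direct summands of $C^*(G)$ with dense union. Each satisfies the bound, applied with the subgroup $W/W'$, and so does their inductive limit.
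\end{proof}

The reduced algebras are quotients of the full ones, so they obey the same estimates.

\begin{corollary}\label{cor_d}
Let $G$ be almost connected, $K$ a maximal compact subgroup, and $d=\dim G/K$. Then
\[
\dn C^*(G)<2(2d^2+2d+5)^{d+4}.
\]
If $G$ is amenable, the exponent can be replaced by $4$.
\end{corollary}

\begin{proof}
Let $W$ be the intersection of the conjugates of $K$. It contains all compact normal subgroups, so $G/W$ is a Lie group. This group acts faithfully on the connected manifold $G/K$ and preserves a Riemannian metric. Hence $n\le d(d+1)/2$. The manifold $G/K$ maps equivariantly onto the symmetric space of the Levi factor, which has dimension at least $2r$. So $2r\le d$. If $G$ is amenable, the Levi factor is compact and $r=0$.
\end{proof}

\begin{corollary}\label{cor_Z}
In Theorem~\ref{main}, assume that $G$ is second countable.
\begin{enumerate}[{\rm(i)}]
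\item A subquotient of $\Ac$ is $\Zc$-stable if and only if it has no elementary subquotient.
\item Every chain of primitive ideals of $\Ac$ has at most $(4n+5)^{2r+4}$ members.
\end{enumerate}
\end{corollary}

\begin{proof}
Elementary algebras are not $\Zc$-stable, and $\Zc$-stability passes to subquotients \cite{TW07}. The rest follows from Theorem~\ref{main} and Lemma~\ref{compl}.
\end{proof}

The analogue of (i) for twisted algebras of finitely generated nilpotent groups is due to Enstad and Vilalta \cite{EV25}. The recent preprint \cite{OAI26} asserts that finite nuclear dimension implies $\Zc$-stability for all separable algebras without elementary subquotients. That would give another way to deduce (i) from Theorem~\ref{main}; we have not used it.

\section{Examples}\label{ex}

For semisimple groups no induction is needed. The infinitesimal character then gives the exact value, without any knowledge of the unitary dual.

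\begin{proposition}\label{ss}
If $S$ is a connected semisimple Lie group with finite centre and real rank $r$, then $\dn C^*(S)=\dn C^*_{\rm red}(S)=r$.
\end{proposition}

\begin{proof}
Fix an Iwasawa decomposition $S=KAN$. Let $\tg$ be a Cartan subalgebra of the centralizer of $\ag$ in the Lie algebra of $K$, and let $\Wc$ be the Weyl group of $(\sg_\CC,(\tg\oplus\ag)_\CC)$. Infinitesimal characters are the points of $(\tg\oplus\ag)^*_\CC/\Wc$.

By the subquotient theorem \cite[Ch.~3]{Wa88}, the infinitesimal character of any $\pi\in\widehat S$ is represented by some $\Lambda\in\lambda+\ag_\CC^*$, with $\lambda$ in a fixed translate of a lattice in $i\tg^*$. Unitarity gives $w\Lambda=-\overline\Lambda$ for some $w\in\Wc$. For fixed $\lambda$ and $w$, the solutions form a real affine subspace or the empty set. Its direction $V_0\subseteq\ag^*_\CC$ satisfies $V_0\cap iV_0=0$, so its dimension is at most $r$. The union $\Sigma$ of this locally finite family is closed, and $X:=\Wc\Sigma/\Wc$ is a base space with $\dim X\le r$.

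By Lemma~\ref{HC} and finiteness of the centre, the map $\widehat S\to X$ is continuous with discrete fibres. The corresponding fibres of $C^*(S)$ are direct sums of elementary algebras, so they have nuclear dimension zero. Thus $\dn C^*(S)\le r$ by \eqref{n_field}.

Conversely, the $K$-bi-invariant elements form a hereditary subalgebra of $C^*_{\rm red}(S)$. The spherical transform identifies it with $C_0(\ag^*/\Wc_\ag)$, where $\Wc_\ag$ is the restricted Weyl group. This algebra has nuclear dimension $r$.
\end{proof}

\begin{example}
Let $\theta$ be irrational and $G=\CC^2\rtimes\RR^3$, where $(a,b,t)$ acts by $\operatorname{diag}(e^{a+it},e^{b+i\theta t})$. This group has a dense open coadjoint quasi-orbit that is not an orbit \cite[Ex.~7.2]{BB21}. As a hull we can take $H=\CC^2\rtimes\CC^2$, where $(z_1,z_2)$ acts by $\operatorname{diag}(e^{z_1},e^{z_2})$. Then $H/G\simeq\RR$ through $\operatorname{Im}z_2-\theta\operatorname{Im}z_1$.

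The hull has only four orbits in the dual of $N=\CC^2$. The open one has stabilizer $(2\pi i\ZZ)^2$ in $H/N$. Its piece of $C^*(G)$ is Morita equivalent to $C_0(\RR)\rtimes(\ZZ+\theta\ZZ)$, hence to an irrational rotation algebra. The next two pieces form a direct sum, each summand Morita equivalent to $C_0(\RR\times\TT)$. The last piece is $C_0(\RR^3)$. So \eqref{n_ext} gives $3\le\dn C^*(G)\le8$.
\end{example}

\begin{example}
Three possible strengthenings of Theorem~\ref{main} are false. The bound must grow with the group, since $\dn C^*(\RR^d)=d$. Compactness of $G/G^0$ cannot be relaxed to amenability, although that suffices for nuclearity: $C^*(\ZZ\wr\ZZ)$ has infinite nuclear dimension (see \cite{EW24}). Finally, nuclear dimension cannot be replaced by decomposition rank. Finite decomposition rank implies strong quasidiagonality \cite{KW04}, which fails for the real $ax+b$ group (see \cite{BB18}).
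\end{example}

\end{document}
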